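# Logarithmic Super-Roughening of Domain Walls in the 2d Random Field Ising Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scaling of a ground state domain wall is determined rigorously for the square-lattice Ising ferromagnet in a weak Gaussian random field of strength $\Delta$. A wall of length $L$ along a lattice axis has width of order $\Delta^2L\ln(\Delta^2L)$. Its energy gain and energy fluctuations have the same form, with the logarithm raised to the powers $3/2$ and $1/2$. The bounds are two-sided, allow for overhangs, and hold from $L\sim\Delta^{-2}$ up to $\ln L\sim\Delta^{-4/3}$, the order of the breakup scale. The wall is thus super-rough by one power of a logarithm, and its roughness exponent is $1$ rather than $6/5$.

PACS: 05.50.+q, 64.60.Cn, 75.10.Nr

A domain wall in a random field magnet pays exchange energy for its length and gains field energy from the area it sweeps. In two dimensions the two terms scale alike, so every length scale contributes to the wall energy. The shape of a single wall therefore depends on how all the smaller scales have renormalized its stiffness.

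Aizenman and Wehr [1] proved that the two-dimensional random field Ising model (RFIM) has no ferromagnetic order, and the decay of correlations is now known to be exponential [2]. Order survives below a breakup length $L_b$. Binder [3] estimated a wall width $\Delta^2L$ and an energy gain $\Delta^2L\ln L$, which give $\ln L_b\sim\Delta^{-2}$. Seppälä, Petäjä and Alava [4] fitted exact ground states to this form. Ding and Wirth [5] later proved that the influence of the boundary is lost at $\ln L\asymp\Delta^{-4/3}$.

The roughness below $L_b$ is less well understood. Scaling and renormalization arguments predict a width $L^\zeta$ with $\zeta=1$ [3,6]. The computations of Ref. [4] gave $\zeta\simeq6/5$, together with a violation of the relation $\theta=2\zeta-1$ for the energy fluctuation exponent. The sharp rigorous results concern substitutes for the lattice model. For a line with quadratic elasticity in a Brownian potential, the width is of order $L$ and the energy gain of order $L\ln L$ [7,8]. For isotropic continuum models, Ried and Wagner [9] proved flatness up to $\ln L\sim\Delta^{-4/13}$, and Cheng, Otto and Palmieri [10] found the asymptotics of the associated isoperimetric problem. As Ref. [9] notes, the surface energy of the lattice lacks the ellipticity that this regularity theory needs. Here we treat the lattice model itself, and find a law different from both $L$ and $L^{6/5}$.

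Place spins $s_u=\pm1$ on the faces of $\mathbb Z^2$, with $\mathcal H=-\sum_{u\sim u'}s_us_{u'}-\sum_uh_us_u$. The fields are independent centered Gaussians of variance $\Delta^2$. Outside $[0,L]\times[-L,L]$ the spins are fixed, up below the horizontal axis and down above it. The wall is a self-avoiding path of broken bonds of the ground state from $(0,0)$ to $(L,0)$, chosen by any fixed rule if there are several.

Let $z_i$ be the height of its highest edge in column $i$, and put $w^2=L^{-1}\sum_i(z_i-\bar z)^2$. Let $H$ be its largest distance from the axis and $V$ its number of vertical edges. Its energy is $E=2L+\min\mathcal H-\mathcal H(\text{flat wall})$, with standard deviation $\delta E$. Brackets denote disorder averages. The letters $c,C$ denote positive absolute constants, and $\asymp$ means equality up to such constants.

**Theorem.** *Let $\Delta\le c$ and $C\Delta^{-2}\le L\le\exp(c\Delta^{-4/3})$, and put $n=\ln(\Delta^2L)$. Then*

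$$\langle w^2\rangle^{1/2}\asymp\langle H\rangle\asymp\Delta^2L\,n,\tag{1}$$

$$2L-\langle E\rangle\asymp\langle V\rangle\asymp\Delta^2L\,n^{3/2},\tag{2}$$

$$\delta E\asymp\Delta^2L\,n^{1/2}.\tag{3}$$

*Moreover, for $\lambda\ge1$,*

$$\mathbb P\big(H>\lambda\Delta^2Ln\big)\le Ce^{-c\lambda^3}+e^{-cn^{3/2}},\qquad \mathbb P\big(H<\lambda^{-1}\Delta^2Ln\big)\le Ce^{-c\ln^2\lambda}+e^{-cn^{3/2}}.\tag{4}$$

The width is decided by energies $n$ times smaller than the total gain, so leading-order energy estimates cannot determine it. We show that *each* of the roughly $n$ length scales supplies a share of order $1/n$. To do so we cut an optimal wall into pieces at an intermediate scale. We then rescale the coarse polygon together with the disorder and rebuild the wall from pieces with the original displacements. This inserts or deletes a scale. Splitting a curve into a coarse polygon and fine pieces is also the starting point of Refs. [8,10].

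We use Gaussian concentration, the Poincaré inequality, Gaussian integration by parts and Dudley's entropy bound, together with five quoted results.

* **(T1)** For independent standard Gaussians on $[-Q,Q]^2\cap\mathbb Z^2$, the sum over every simply connected set is at most $C\ln^{3/4}Q+u$ times its perimeter, except with probability $e^{-u^2/2}$. This is the Leighton–Shor bound [11], in the form of Ref. [5], Proposition 2.2.
* **(T2)** For finitely many Lipschitz functions $F_j$ and independent standard Gaussian vectors $g,g'$, one has $\langle\max_j|F_j(g)-\langle F_j\rangle|\rangle\le\frac\pi2\langle\max_j|\nabla F_j(g)\cdot g'|\rangle$ (Maurey–Pisier [12]).
* **(T3)** A class of functions bounded by $1$, whose subgraphs shatter no five points, is covered by $(C/\rho)^C$ balls of radius $\rho<1$ in $L^2$ of any probability measure [13].
* **(T4)** Every generic plane drawing of the complete graph $K_5$ has two nonadjacent edges that cross an odd number of times (Hanani–Tutte [14]).
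* **(T5)** Any sequence of plane vectors of norm at most $1$ can be given signs so that all partial sums have norm at most $4$ (Bárány–Grinberg [15]).

We begin with the ground state. Let $A$ be a large constant, and let $p$ be the least power of two with $p\ge A^2\Delta^2n^{3/2}$. In the range of the theorem, $n$ is large and $p\le1$. Compress the horizontal direction by $p$, so that the lattice becomes $\mathbb L=p\mathbb Z\times\mathbb Z$. All lengths and areas refer to this plane from now on. Put

$$\Lambda=pL,\qquad w_0=\Lambda/\sqrt n,\qquad U=\Lambda/n,\qquad \kappa=\Delta/\sqrt p\asymp n^{-3/4}.$$

The right sides of (1), (2) and (3) are of order $w_0$, $\Lambda$ and $U$. Also $e^n\le\Lambda\le e^{1.1n}$.

Write $h_u=\kappa\,\xi(1_u)$, where $\xi$ is a white noise in the plane. For a polygonal curve $\gamma$, let $\omega_\gamma$ be the clockwise winding number of $\gamma$ closed by its chord, and let $W(\gamma)=\xi(\omega_\gamma)$. A lattice walk with $\#\gamma$ edges and displacement $v$ has energy

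$$\mathcal E(\gamma)=\#\gamma-v_1/p-\kappa W(\gamma).\tag{5}$$

If $\gamma$ is cut into pieces $\gamma_j$ whose chords form the polygon $X$, then

$$\mathcal E(\gamma)=\sum_j\mathcal E(\gamma_j)-\kappa W(X).\tag{6}$$

A lattice path is *admissible* if each subarc is at most twice as long as its chord. Paths monotone in both coordinates are admissible.

A *tube* is a convex polygon $R\subset\mathbb B=[-e^{3n},e^{3n}]^2$, of area $|R|\ge1$, in which any two lattice points are joined by a monotone path. Axis-parallel rectangles have this property. So does the sum of a segment and $[-r,r]^2$ with $r\ge1$, which we call a tube of radius $r$. Indeed, it is a rectangle cut by a slab, and one of the two monotone steps towards the target always stays in the slab.

Let $T(x,y)$ be the least energy of an admissible path from $x$ to $y$. Define $T_R$ by confining the path to $R$. For $r\ge2$, define $T_r$ by confining it to distance $r$ from its chord. Put $\tau(v)=\langle T(0,v)\rangle$ and $\tau_r(v)=\langle T_r(0,v)\rangle$. Finally, let $\gamma_*$ and $T_*$ be the admissible minimizer and its energy for the endpoints $0,(\Lambda,0)$ and the tube $[0,\Lambda]\times[-\Lambda,\Lambda]$.

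An event is *rare* if its probability is at most $e^{-cn^{3/2}}$. The passage energies and error terms below have standard deviation at most $e^{Cn}$. By the one-sided Chebyshev inequality, a linear inequality between them that holds outside a rare event passes to the means with an error of at most $1$.

**Lemma 1.** *If $A$ is large, the following hold on an event $\mathcal G$ with rare complement.*

*(i) Every closed walk in $\mathbb B$ has $\kappa|W|\le(\text{length})/100$.*

*(ii) In any tube, the walk of least energy between two lattice points is unique and admissible.*

*(iii) The wall is $\gamma_*$, and $E=2L+2T_*$.*

*Using (iii) on the whole probability space changes the first two moments of $w,H,V$ and $E-2L$ by $o(1)$.*

*Proof.* For $k\ge0$ with $2^kp\le1$, let $\mathbb B_k$ be $\mathbb B$ stretched vertically by $2^k$. Let $\mathcal G_k$ be the event that every closed walk in $\mathbb B_k$, with $a$ horizontal and $b$ vertical edges, satisfies

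$$\kappa|W|\le(2^kpa+b)/100.\tag{7}$$

Stretch the plane horizontally by $2^k$. Then $\mathbb B_k$ becomes a square of half-side $Q=2^ke^{3n}$, and $\kappa$ becomes $2^{-k/2}\kappa$. Move each vertical edge to the nearest integer abscissa. This gives a closed walk on $\mathbb Z^2$ of length at most $2^kpa+2b$, and (T1) applies to its simple loops.

Each moved edge changes $W$ by a Brownian increment within one of $O(Q^2)$ unit intervals. All these increments are at most $C\ln^{3/4}Q$, except with probability $e^{-\ln^{3/2}Q}$. Since $2^{-k/2}\kappa\ln^{3/4}Q\le C/A$, we obtain $\mathbb P(\mathcal G_k^c)\le e^{-c(n+k)^{3/2}}$. Put $\mathcal G=\bigcap_k\mathcal G_k$. This gives (i).

By (i), closed walks have positive energy, so minimizers exist and are self-avoiding. They are almost surely unique. Compare a subpath of length $l$ with a monotone path of length $l_0$ between its ends. Their numbers of edges differ by at least $l-l_0$, so $l-l_0\le(l+l_0)/100$. Thus $l$ is at most $101/99$ times the $\ell^1$ distance between the ends. This extends from vertices to all points, because on a product of two edges both sides are affine on the two halves cut by a diagonal. Hence (ii) holds.

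The broken bonds of any configuration, suitably oriented, form a path from $0$ to $(\Lambda,0)$ together with closed walks. Twice their total energy is $\mathcal H-\mathcal H(\text{flat wall})$. When (7) holds with $2^kp=1$, the ground state therefore consists of a single path.

If this path lies in $\mathbb B_k$ and $\mathcal G_k$ holds, comparison with the flat wall gives $V,|\mathcal E|\le2^k\Lambda/40$. For $k\ge1$ the path then lies in $\mathbb B_{k-1}$. Descending in $k$ and applying (ii) proves (iii).

If the descent stops at $k$, the four quantities are at most $2^k\Lambda$. If it cannot start, which has probability at most $e^{-c\ln^{3/2}L}$, we use that their fourth moments are at most $L^C$. Summing over these cases proves the last claim. ∎

For $\ell\ge2$ we also need the crude bound

$$\big\langle\max|W(\gamma)|\big\rangle\le C\ell^{8/5},\tag{8}$$

where the maximum is over admissible paths in a square of side $\ell$. To see it, close $\gamma$ by an L-shaped path, which changes $W$ by a triangle. What remains is a sum, over at most $C\ell$ vertical edges, of values of $O(\ell)$ Brownian motions run for time $\ell$. The supremum over triangles in any convex set $R$ has mean at most $C|R|^{1/2}$, by Dudley's bound after an area-preserving linear map.

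The cut points of a wall depend on the disorder, so we need concentration that is uniform over endpoints. A union bound would lose an unbounded factor, which planarity allows us to avoid. Put

$$Z_R=\max_{x,y\in R\cap\mathbb L}\big|T_R(x,y)-\langle T_R(x,y)\rangle\big|+\kappa\sup_{\triangle\subset R}|W(\triangle)|.$$

**Lemma 2.** *For every tube, $\langle Z_R\rangle\le C\kappa|R|^{1/2}$. Moreover $Z_R$ is a $C\kappa|R|^{1/2}$-Lipschitz function of the noise in $R$.*

*Proof.* Let $\ell$ be the diameter of $R$, so that $R$ lies in a rectangle of length $\ell$ and area at most $2|R|$. Let $\gamma\subset R$ be admissible, and let $z\in R$ be at distance $d$ from its endpoints. We claim that

$$|\omega_\gamma(z)|\le C\ln(2\ell/d).\tag{9}$$

By admissibility, all visits to the disc of radius $d/10$ about $z$ belong to one simple crosscut of the disc of radius $d/2$. This crosscut sweeps a bounded angle about $z$. The rest of the path sweeps at most $C\ln(2\ell/d)$, since a disc of radius $t$ contains length at most $4t$. This proves (9).

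It follows that $\|\omega_\gamma\|_2^2\le C|R|$, which gives the Lipschitz bound. For small $\rho$, the points within $C\rho\ell$ of the endpoints contribute at most $C\rho\ln^2(1/\rho)|R|$ to this integral.

We now show that on $\mathcal G$ the winding functions of all minimizers in $R$ are covered by $\rho^{-C}$ sets of squared diameter $C\rho\ln^2(1/\rho)|R|$. The lemma then follows from (T2) and Dudley's bound, with (8) used off $\mathcal G$.

Divide the rectangle into $\lceil1/\rho\rceil^2$ similar cells, and classify minimizers by the cells containing their endpoints. Within a class, the quadrilateral between two chords has area at most $C\rho|R|$. Enclose the two cells in discs $D_1,D_2$ of radius $\rho\ell$, in general position with respect to the lattice. If the discs are within $20\rho\ell$ of each other, the class already has the required diameter.

Otherwise, keep each path from its last visit to $D_1$ until its next visit to $D_2$. The discarded parts lie in the tripled discs. The retained part crosses the annulus obtained by removing $D_1,D_2$ from the sphere.

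Pass to the covering strip $\mathbb R\times[0,1]$, with deck translation $+1$, and fix a lift $\tilde z$ of each point $z$. Lift each path so that it separates $\tilde\infty$ from $\tilde\infty+1$. Let $\Sigma_\gamma$ be its left side, and put

$$k_\gamma(z)=\max\{j:\tilde z+j\in\Sigma_\gamma\}.$$

The difference $k_\gamma-k_{\gamma'}$ vanishes at infinity and has unit jumps across the two paths. Outside the tripled discs it therefore equals $\pm(\omega_\gamma-\omega_{\gamma'})$, up to the quadrilateral between the chords. By (9) and (T3), it suffices to prove that the sets $\Sigma_\gamma$ shatter no five points off the lifted lattice edges.

Glue a second strip to the first along both boundary lines, forming a cylinder. Close each lifted path by a straight segment in the second strip, and extend $\Sigma_\gamma$ to an open connected side of this closed curve. We claim that $\Sigma_\gamma\setminus\overline{\Sigma_{\gamma'}}$ is connected.

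Its part in the second strip is convex. Suppose that a component $O$ misses that strip. Then the oriented boundary of $O$ is $\alpha-\alpha'$, where $\alpha,\alpha'$ are sets of directed edges of the two lifted paths. Project to the plane and exchange these sets.

Each of the flows $\gamma-\alpha+\alpha'$ and $\gamma'-\alpha'+\alpha$ is a path in $R$ with the old endpoints, plus closed walks. Their total energy is unchanged. Since closed walks have positive energy and minimizers are unique, $\alpha$ and $\alpha'$ have the same projection. The function counting preimages in $O$ then has no jumps. This is impossible, since it vanishes on $D_1$ but not everywhere. The claim follows.

We finish with a planarity argument of the kind used for pseudo-disks [16]. Suppose five points are shattered. For each pair $ij$, choose a set $\Sigma_{ij}$ containing just that pair, and join the pair by an arc $e_{ij}$ inside it. For disjoint pairs $ij$ and $kl$, the claim gives further arcs $e\subset\Sigma_{ij}\setminus\overline{\Sigma_{kl}}$ and $e'\subset\Sigma_{kl}\setminus\overline{\Sigma_{ij}}$ with the same ends. The closed curves $e_{ij}\cup e$ and $e_{kl}\cup e'$ cross an even number of times, and all their crossings are between $e_{ij}$ and $e_{kl}$. The cylinder is planar, so this contradicts (T4). ∎

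Consider a deterministic collection of at most $e^{CM}$ lists of tubes. Suppose each list has at most $CM$ members, has total area at most $a$, and covers no point more than $C$ times. By Lemma 2 and Cauchy–Schwarz, $\sum Z_R$ over one list has mean at most $C\kappa\sqrt{aM}$ and is $C\kappa\sqrt a$-Lipschitz. A union bound gives

$$\mathbb P\Big(\max_{\text{lists}}\sum Z_R>C\kappa\sqrt a\,(\sqrt M+u)\Big)\le e^{-u^2}.\tag{10}$$

Let $r\ge2$ and $Mr\le C\ell$. A deterministic family of polygons with vertices in $\mathbb L$ is *$(\ell,r,M)$-regular* if:

* each member has at most $CM$ edges and length at most $C\ell$;
* a disc of radius $r$ meets at most $C$ edges of any member;
* each member agrees, vertex by vertex and within $Cr$, with one of $e^{CM}$ reference polygons.

Multiplying $r$ by a constant preserves regularity. All polygons below lie within $Ce^{2n}$ of the origin.

**Lemma 3.** *For a regular family there are a radius $r'=Cr$ and a variable $Z$, with $\mathbb P\big(Z>C\kappa\sqrt{\ell r}(\sqrt M+u)\big)\le e^{-u^2}$, such that every member $X=(x_0,\dots,x_m)$ with edges $v_j$ satisfies*

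$$\sum_jT_r(x_{j-1},x_j)\ge\sum_j\tau_{r'}(v_j)-Z,\tag{11}$$

$$T(x_0,x_m)\le\sum_j\tau_r(v_j)-\kappa W(X)+Z\quad\text{on }\mathcal G,\tag{12}$$

$$\kappa|W(X)-W(\tilde X)|\le Z.\tag{13}$$

*Here $\tilde X$ is any polygon whose vertices are within $r$ of those of $X$.*

*Proof.* Put tubes $R_j$ of radius $Cr$ around the reference edges, and one more around the reference chord. Let $Z$ be twice the maximum in (10). Between $x_{j-1}$ and $x_j$ we have $T_r\ge T_{R_j}\ge T_{r'}$. Replacing $T_{R_j}$ by its mean gives (11). With (6) and Lemma 1(ii), it also gives (12). The difference in (13) consists of two triangles per tube. ∎

We now come to the wall energy. Let $g(K)=\langle\max W\rangle$, where the maximum is over the monotone staircases of $\mathbb Z^2$ from $0$ to $(K,K)$. By linear invariance of white noise, the best ordering of $K$ steps $v$ and $K$ steps $v'$ yields $|v\wedge v'|^{1/2}g(K)$ on average. The next bound is a Gaussian form of Shor's bound for up-right matchings [17]. We include a proof.

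**Lemma 4.** *For large powers of two, $g(K)\ge cK\ln^{3/4}K$.*

*Proof.* Let $m=\lfloor\frac12\log_2K\rfloor$, and let $\vartheta$ be a power of two with $1/8<\vartheta\sqrt m\le1/4$. For $k\le m$ and $\sigma\in\vartheta\mathbb Z$ with $|\sigma|\le3/4$, the vector $v=K2^{-k}(1+\sigma,1-\sigma)$ has nonnegative integer coordinates. We define a family of staircases with displacement $v$ recursively.

If $k=m$ or $|\sigma|\ge1/2$, take a single staircase within distance $2$ of the chord. Otherwise take all concatenations, in either order, of members of the families for the two vectors $v_\pm$ with parameters $(k+1,\sigma\pm\vartheta)$. These lie in a convex set $D$ of area at most $Ca$, where $a=|v_+\wedge v_-|=\vartheta K^24^{-k}$.

Let $Y_1,Y_2$ be the maxima of $W$ for the two orders. Each has mean equal to the sum of the mean maxima for $v_+$ and $v_-$. By integration by parts, the covariance of $Y=Y_1-Y_2$ with $\xi(1_D)$ is the difference of the mean signed areas of the two maximizers. By translation invariance, this is $\pm a$. Hence $\langle Y^2\rangle\ge ca$.

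Concentration gives $\langle Y^4\rangle\le Ca^2$, so $\langle|Y|\rangle\ge c\sqrt a$ by Hölder's inequality. Choosing the better order thus gains $\frac12\langle|Y|\rangle\ge c\sqrt\vartheta K2^{-k}$.

Along a uniformly chosen branch, $\sigma$ is a random walk with steps $\pm\vartheta$. By Kolmogorov's inequality, at least three quarters of the branches never reach $|\sigma|\ge1/2$. The total gain is at least $cm\sqrt\vartheta K$. ∎

For $e^{n/3}\le s\le e^{2n}$, define the best mean energy per unit length up to scale $s$:

$$f(s)=\min\big\{\tau(v)/v_1:\ v\in\mathbb L,\ e^{n/4}\le v_1\le s,\ |v_2|\le e^{2n}\big\}.$$

This function is nonincreasing. Comparing an admissible path with a fixed monotone one through Lemma 1(i) gives, for $v_1\ge0$,

$$\tau(v)\ge|v_2|-0.03\,(v_1+|v_2|)-1.\tag{14}$$

For an upper bound, order $K$ steps $(d,1)$ and $K$ steps $(d,-1)$ optimally. Here $d$ is a large fixed integer and $e^{n/4}\le2Kd\le e^{n/3}$. Realize each step by a horizontal run followed by a vertical edge. The resulting path is admissible. The small triangles this adds change $W$ by at most $CK\sqrt d$ in mean, even when maximized over all orderings, of which there are at most $4^K$. Hence

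$$\tau(2Kd,0)\le2K-\kappa K\sqrt d\,(cn^{3/4}-C)\le-K.$$

Together with (14), this gives

$$-1\le f(s)\le-c,\tag{15}$$

and shows that a minimizing $v$ has $|v_2|\le v_1$. The central estimate says that this gain is spread evenly over the scales.

**Lemma 5.** *For $K\ge2$ and $e^{n/2}\le s\le Ks\le e^{2n}$,*

$$\frac{c\ln K-C}{n}\le f(s)-f(Ks)\le\frac{C\ln K}{n}.\tag{16}$$

*Proof.* By iteration and monotonicity, it suffices to prove $f(0.6s)\le f(s)+C/n$ and, for one constant $K$, $f(Ks)\le f(s)-1/n$.

Let $v$ attain $f(s)$ and put $\ell=v_1$. Let $\gamma$ be the minimizer for $T(0,v)$, parametrized by arclength on $[0,S]$, so that $\ell\le S\le3\ell$. Cutting $\gamma$ at time $t$ means cutting at the last vertex visited by then.

*Step 1: the coarse polygon.* Let $\mathcal D_k$ be the set of dyadic subintervals of $[0,S]$ of level $k$. For a dyadic interval $J$, let $d_J$ be the distance from $\gamma$ at the midpoint of $J$ to the average of its two endpoint values. Put

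$$\beta_I=\sum_{j\ge0}\max\{d_J:J\subset I,\ |J|=2^{-j}|I|\},$$

a variant of Jones's numbers [18]. It increases with $I$, is at most $|I|$, and bounds the deviation of $\gamma$ from its linear interpolation on $I$.

Bessel's inequality for the Haar expansion of $\gamma'$ gives $4\sum_Jd_J^2/|J|\le S$. By Cauchy–Schwarz,

$$\beta_I^2\le C\sum_{J\subset I}(|I|/|J|)^{1/2}d_J^2,$$

and therefore $\sum_I\beta_I^2/|I|\le CS$. Define

$$r_i=\frac{2^{-i}\ell}{\sqrt n},\qquad q_k=2^{-k}\sum_{I\in\mathcal D_k}\frac{\beta_I^2}{r_k^2},\qquad \mu_i=1+\sum_k2^{-|k-i|/2}q_k.$$

Let $\mathcal I=\{i:n^3\le2^i\le\ell/n\}$ and $i_1=\max\mathcal I$. Then $|\mathcal I|\asymp n$, and

$$\sum_{0\le i\le i_1}\mu_i\le Cn.\tag{17}$$

Fix $i\le i_1$ and a constant $B\ge1$, and put $r=Br_i$. Split every interval that has level below $i$ or has $\beta_I>r$. Call the leaves of this tree *blocks*. Cutting $\gamma$ at the ends and midpoints of the blocks gives a polygon $X$.

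To count these polygons, let $\nu_I=\lceil\log_2(\beta_I/r_i)\rceil_+$. Use $\nu_I\le2(\beta_I/r_i)^{1/2}$ at levels up to $i$, and $\nu_I\le(\beta_I/r_i)^2$ at the finer levels. This gives $\sum_I\nu_I\le C2^i\mu_i$.

If $\mu_i\le\mu$, the tree therefore has at most $C2^i\mu$ nodes, and there are at most $e^{C2^i\mu}$ choices for the tree with its labels $\nu_I$. Round the cut points to $r_i\mathbb Z^2$. Given its rounded ends, an interval has at most $C4^{\nu_I}$ possible rounded midpoints. So the rounded polygon also takes at most $e^{C2^i\mu}$ values.

Every block has length at least $r/2$, and every piece is within $2r$ of its chord. By admissibility, a disc of radius $r$ meets boundedly many edges of $X$.

Now restrict to $i\in\mathcal I$ and $\mu_i\le B$, and put $M=2^i$. The polygons arising from all such admissible paths form an $(\ell,r,M)$-regular family, and $\kappa\sqrt{\ell rM}\asymp\ell/n$. By (6) and (11), outside a rare event and for all such $i$,

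$$\sum_j\tau_{r'}(v_j)-\kappa W(X)\le T(0,v)+C\ell/n.\tag{18}$$

*Step 2: deleting a scale.* For large $B$, (17) provides $i\in\mathcal I$ with $\mu_i\le B$. Let $X^\circ$ be the polygon through the ends of the blocks. The two edges of $X$ in a block differ by at most $3r$. Apply (T5) to these differences. It distributes the edges between two polygons starting at $0$, each taking one edge per block, whose vertices are within $Cr$ of those of $\frac12X^\circ$.

Let $Y$ be the one with the smaller sum of $\tau_{r'}$ over its edges. That sum is at most half the sum in (18). The possible $Y$ again form an $(\ell,r,M)$-regular family.

Rescale $\xi$ to a white noise $\xi'$ with $W'(\frac12\Pi)=\frac12W(\Pi)$ for every polygon $\Pi$. Primes on $W$ and $T$ refer to this noise. Two applications of (13) give $\kappa W'(Y)\ge\frac12\kappa W(X)-C\ell/n$. If $y$ is the endpoint of $Y$, then (12) and (18) give, outside a rare event,

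$$T'(0,y)\le\tfrac12T(0,v)+C\ell/n.$$

The point $y$ is random, but it is within $C\ell/n^3$ of $v/2$. Continue from it to the right, and then vertically, to a fixed lattice point $v'$ nearest to $v/2+(\ell/n^2,0)$. Steps to the right are free in (5), and the vertical steps cost at most $Cr$. The field term changes by two triangles in a fixed tube of area $C\ell^2/n^2$. By Lemma 2, this change is at most $C\ell/n$ outside a rare event.

Taking means gives $\tau(v')\le\frac12\tau(v)+C\ell/n$. If $\ell>0.6s$, it follows that $f(0.6s)\le f(s)+C/n$. If $\ell\le0.6s$, then $f(0.6s)=f(s)$.

*Step 3: a scale at which the wall bends.* Let $\Pi_i$ be the polygon obtained by cutting at all dyadic times of level $i$. By (15) and concentration, $T(0,v)\le-c\ell$ outside a rare event.

The pieces at level $i_1$ have length of order $n$. Put them in squares of side $Cn$ centered on $n\mathbb Z^2$, for which there are at most $e^{C\ell/n}$ possible lists. By (8) and (10), their total energy is at least $-C\kappa n^{3/5}\ell=-o(\ell)$. So (6) gives $\kappa W(\Pi_{i_1})\ge c\ell$, again outside a rare event.

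The polygons $\Pi_i$ and $\Pi_{i+1}$ differ by triangles $\triangle_I$, $I\in\mathcal D_i$. Let $\eta_I\le\beta_I+2$ be the distance from the apex of $\triangle_I$ to its base segment, and put

$$\alpha_i=2^{-i}\sum_{I\in\mathcal D_i}\eta_I/r_i,\qquad\bar\alpha=n^{-1}\sum_{i<i_1}\alpha_i.$$

Fix a small $\delta>0$ and round the bases to $\delta r_i\mathbb Z^2$. Enclose $\triangle_I$ in the tube about its rounded base whose radius is the least $2^j\delta r_i\ge\eta_I+\delta r_i$.

By admissibility these tubes have bounded overlap. Their total area is at most $C\ell r_i(\alpha_i+\delta)$, and also at most $C\ell^22^{-i}$. By Step 1, there are at most $\exp(C2^i\mu\ln(1/\delta))$ possible lists when $\mu_i\le\mu$.

Apply (10) with $u=\delta n^{3/4}$, for every $i$ and every dyadic bound on $\mu_i$ and on the area. The number of cases is polynomial in $n$. Outside a rare event,

$$\kappa\sum_{I\in\mathcal D_i}W(\triangle_I)\le\frac{C\ell}n\sqrt{(\alpha_i+\delta)\,\mu_i\ln(1/\delta)}+C\delta\ell\,2^{-i/2}.$$

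Summing over $i<i_1$ and using (17) gives $c\le C\sqrt{(\bar\alpha+\delta)\ln(1/\delta)}+C\delta$. For a small constant $\delta$, this forces $\bar\alpha\ge c$.

Since $\alpha_i\le2\sqrt{\mu_i}$, the levels with $\mu_i>B$ contribute at most $C/\sqrt B$ to $\bar\alpha$. The $O(\ln n)$ levels with $2^i<n^3$ contribute $o(1)$. The intervals with $\beta_I>Br_i$ contribute at most $C/B$.

Hence, for a large constant $B$, some $i\in\mathcal I$ has $\mu_i\le B$ and has at least $c2^i$ intervals with $\beta_I\le Br_i$ and $\eta_I\ge cr_i$. These intervals are blocks, and we call them *bent*. The two edges $e,e'$ of a bent block have length of order $\sqrt n\,r$, differ by at most $3r$, and satisfy $|e\wedge e'|\asymp\ell r/M$.

*Step 4: inserting scales.* Let $K$ be a large fixed power of two. The constants in this step do not depend on $K$. Rescale the noise so that now $W'(K\Pi)=KW(\Pi)$.

Form $Y$ by repeating each edge of $X$ $K$ times, allowing any order of the $2K$ steps within each bent block. This polygon ends at $Kv$. Let $\tilde X$ be $X$ rounded to $(r/K)\mathbb Z^2$, and build $\tilde Y$ from $\tilde X$ with the same orders. The vertices of $Y$ and $\tilde Y$ are within $Cr$ of each other. There are at most $e^{CM\ln K}$ choices of $\tilde X$ with its bent blocks, and at most $e^{CKM}$ choices of $\tilde Y$.

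The part of $Y$ that comes from one block stays within $CKr$ of the dilated edges of that block. So only boundedly many blocks come near any point. Within a bent block each step advances at least $r$ along the chord, and the other edges have length at least $cr$. The possible $Y$ therefore form a $(K\ell,r,KM)$-regular family, for which the errors in Lemma 3 are at most $CK\ell/n$.

Fix $\tilde X$ and its bent blocks, and maximize $W'(\tilde Y)-W'(K\tilde X)$ over the orders. Rounding changes each $|e\wedge e'|$ by a relative amount $O(1/K)$. By Lemma 4, the maximum has mean at least $cK\sqrt{\ell rM}\ln^{3/4}K$.

This maximum depends on the noise in parallelograms of bounded overlap and total area at most $CK^2\ell r$, and it is $CK\sqrt{\ell r}$-Lipschitz. Take a union bound over $\tilde X$ and the bent blocks, and then use (13). Outside a rare event, some choice of orders has

$$\kappa W'(Y)\ge K\kappa W(X)+\big(c\ln^{3/4}K-C\ln^{1/2}K\big)K\ell/n.$$

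For large $K$, (12) and (18) now give $T'(0,Kv)\le KT(0,v)-2K\ell/n$. Taking means yields $f(Ks)\le f(s)-1/n$. ∎

Put $f_*=f(\Lambda)$. The mean energy of the wall satisfies

$$\Lambda f_*\le\langle T_*\rangle\le\Lambda f_*+CU.\tag{19}$$

The first inequality follows from the definition of $f$. For the second, build a deterministic polygon outwards from the middle of the axis, in stages $j=5,\dots,\lceil\log_2n\rceil$. At stage $j$, let $s=2^{-j}\Lambda$, let $v$ attain $f(s)$, and let $\bar v=(v_1,-v_2)$. Attach pairs $v,\bar v$ at both ends as long as the ends stay at least $3s$ from the sides of the box. Admissible paths along these edges stay in the tube that defines $T_*$.

Stage $j$ covers a horizontal length of at most $C2^{-j}\Lambda$. By (16), its mean energy per unit length is at most $f_*+Cj/n$. Fill the remaining length, at most $CU$, with flat pieces. A deterministic polygon has $\langle W\rangle=0$, so (6), (15) and Lemma 1(ii) give (19). Together with (15), this proves the energy estimate in (2).

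It remains to find the roughness. The upper bound in (16) makes the wall stiff, because a cheap tilt could be used to gain too much at larger scales. For $\lambda\ge1$ with $r=\lambda w_0\le2\Lambda$, let $R_\lambda=[0,\Lambda]\times[-r,r]$ and $Z_\lambda=Z_{R_\lambda}$. By Lemma 2,

$$\mathbb P\big(Z_\lambda>C\sqrt\lambda\,U(1+u)\big)\le e^{-u^2}.\tag{20}$$

**Lemma 6.** *Suppose $\gamma_*\subset R_\lambda$ visits a vertex $x$ and later a vertex $x+(\ell,y)$, with $\ell\ge r/4$. Then*

$$T_*\ge\Lambda f_*+cy^2/\ell-C\sqrt\lambda\,U-3Z_\lambda.\tag{21}$$

*Proof.* Cut $\gamma_*$ at the two vertices. In (6), replacing the three pieces by their mean passage energies in $R_\lambda$ and dropping the polygon term costs at most $3Z_\lambda$. By the definition of $f$, or by (14) for short displacements, each outer piece contributes at least $f_*$ times its horizontal displacement, minus $U$.

An admissible path in $R_\lambda$ overshoots the abscissas of its ends by at most $2r$. It thus stays within $4r$ of its chord. For $v=(\ell,y)$, it remains to prove

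$$\tau_{4r}(v)\ge\ell f_*+cy^2/\ell-C\sqrt\lambda\,U.$$

Let $k=\lfloor c_0n(y/\ell)^2\rfloor$, with $c_0$ small, and let $K=2^k$. If $K$ is below the threshold of Lemma 4, then $y^2/\ell\le CU$, and the definition of $f$ suffices.

Otherwise, note that $|y|\le8\ell$, so $2K\Lambda\le e^{2n}$. The orderings of $K$ steps $v$ and $K$ steps $\bar v$ form a $(K\ell,4r,K)$-regular family. By reflection symmetry, (12) and Lemma 4,

$$\frac{\tau(2K\ell,0)}{2K}\le\tau_{4r}(v)-c\kappa\sqrt{\ell|y|}\,k^{3/4}+C\sqrt\lambda\,U.$$

By (16), the left side is at least $\ell f(2K\Lambda)\ge\ell f_*-C\ell k/n$. The two terms containing $k$ combine to at least $(c\,c_0^{3/4}-Cc_0)\,y^2/\ell$. This coefficient is positive for small $c_0$. ∎

*Proof of the theorem.* By Lemma 1 we may work with $\gamma_*$, for which $H\le\Lambda$.

We first bound the height from above. Let $\lambda$ run through the powers of two, and let $\lambda_0$ be a large one. Suppose $\lambda>\lambda_0$ and $\lambda w_0/2<H\le\lambda w_0$. Apply (21) to an extreme vertex and the end of the wall farther from it. For a constant $c_1$, this gives

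$$T_*\ge\Lambda f_*+2c_1\lambda^2U-3Z_\lambda.\tag{22}$$

Let $m=\langle T_{R_{\lambda_0}}(0,(\Lambda,0))\rangle$. If $H\le\lambda_0w_0$, then $T_*\ge m-Z_{\lambda_0}$. In all cases, therefore,

$$T_*\ge\min\{m,\ \Lambda f_*+c_1\lambda_0^2U\}-Z_{\lambda_0}-\sum_\lambda(3Z_\lambda-c_1\lambda^2U)_+.$$

By (20), the subtracted terms have mean at most $C\sqrt{\lambda_0}\,U$. Fix $\lambda_0$ so large that (19) excludes the second entry of the minimum. Then $m\le\Lambda f_*+CU$, and so

$$T_*\le\Lambda f_*+CU+Z_{\lambda_0}.\tag{23}$$

By (20), inequalities (22) and (23) hold together with probability at most $Ce^{-c\lambda^3}$. This proves the first bound in (4). Since $w\le H$, it also proves the upper bounds in (1).

To bound the height from below, suppose $H\le r=w_0/K$ for an integer $4\le K\le e^{n/4}$. Cut $\gamma_*$ at its first visits to the abscissas $p\lfloor jL/K\rfloor$, $0<j<K$. The pieces lie in $K$ fixed rectangles of height $2r$, with bounded overlap and total area at most $C\Lambda r$. The polygon term in (6) consists of two triangles per rectangle. The lower bound in (16) gives

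$$T_*\ge\Lambda f(2\Lambda/K)-2\sum Z_R\ge\Lambda f_*+(c\ln K-C)U-2\sum Z_R.$$

By (10), $\sum Z_R\le CU(1+u)$ except with probability $e^{-u^2}$. Comparison with (23) gives $\mathbb P(H\le w_0/K)\le Ce^{-c\ln^2K}$. Larger $K$ are covered by the last term in (4). This completes (4) and shows that $\langle H\rangle\asymp w_0$.

A thin spike could make $H$ large while $w$ stays small, and we now exclude this. For a large constant $\lambda$, with probability at least $1/2$ we have $cw_0\le H\le\lambda w_0$ and $Z_\lambda,Z_{\lambda_0}\le CU$. By admissibility, vertices at horizontal distance $\ell\ge10\lambda w_0$ are then visited from left to right. By (21) and (23), their height difference obeys

$$y^2\le Cw_0^2\,\ell/\Lambda.$$

Take a small constant $\delta$. All vertices over $[\delta\Lambda,2\delta\Lambda]$ are then within $H/3$ of the axis. Over another interval of the same length, near the extreme vertex, all vertices lie on one side of the axis at distance at least $2H/3$. Hence $w\ge cw_0$ on this event, which completes (1).

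For the energy fluctuations, let $D$ be the upper half of $R_\lambda$, where $\omega_{\gamma_*}\in\{0,1\}$. The last paragraph and reflection symmetry give $\langle\int_D\omega_{\gamma_*}\rangle\ge c\Lambda w_0$. Integration by parts gives

$$\operatorname{Cov}\big(T_*,\xi(1_D)\big)=-\kappa\Big\langle\int_D\omega_{\gamma_*}\Big\rangle,$$

so $\operatorname{Var}T_*\ge c\kappa^2\Lambda w_0\ge cU^2$. The Poincaré inequality gives $\operatorname{Var}T_*\le2\kappa^2\Lambda\langle H\rangle\le CU^2$. This proves (3).

Finally, $V\le2\Lambda$ by admissibility. By (15), (19) and concentration, $\kappa W(\gamma_*)\ge c\Lambda$ outside a rare event. Repeat the proof of (7) with a small constant factor $\delta$ in place of $2^k$. Outside a rare event, it gives $\kappa W(\gamma_*)\le\delta^{-1/2}(3\delta\Lambda+V)$. For small $\delta$ this forces $V\ge c\Lambda$, which completes (2). ∎

In conclusion, the ratio $w/L$ for a lattice-aligned RFIM wall does grow with $L$, as Ref. [4] observed, but only logarithmically. Equation (1) interpolates between Binder's width $\Delta^2L$ at $L\sim\Delta^{-2}$ and the continuum value $\Delta^{2/3}L$ at $\ln L\sim\Delta^{-4/3}$. The energy gain (2) becomes comparable to $L$ at the latter scale, in agreement with Ref. [5]. The vertical length per column grows as $\Delta^2n^{3/2}$. The results also give $\delta E\asymp\Gamma\langle w^2\rangle/L$, with a scale-dependent stiffness $\Gamma=\Delta^{-2}n^{-3/2}$. Thus $\theta=2\zeta-1$ holds for the exponents and fails for the logarithmic corrections.

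The function in (1) has logarithmic slope $1+1/\ln(\Delta^2L)$. For $\Delta=2/3$ and $L$ from $100$ to $1000$, this falls from $1.26$ to $1.16$, which suggests an origin for the measured $\zeta=1.20\pm0.05$. The comparison is only indicative, since those data used bimodal fields of moderate strength and different boundary conditions. The limiting amplitudes in (1)–(3), non-Gaussian fields, positive temperatures and the multiscaling reported in Ref. [4] are not treated here.

---

[1] M. Aizenman and J. Wehr, Phys. Rev. Lett. **62**, 2503 (1989).

[2] J. Ding and J. Xia, Invent. Math. **224**, 999 (2021); M. Aizenman, M. Harel and R. Peled, J. Stat. Phys. **180**, 304 (2020).

[3] K. Binder, Z. Phys. B **50**, 343 (1983).

[4] E. T. Seppälä, V. Petäjä and M. J. Alava, Phys. Rev. E **58**, R5217 (1998); cond-mat/9810380.

[5] J. Ding and M. Wirth, Duke Math. J. **172**, 1781 (2023); arXiv:2011.08768.

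[6] G. Grinstein and S.-K. Ma, Phys. Rev. B **28**, 2588 (1983); D. S. Fisher, Phys. Rev. Lett. **56**, 1964 (1986).

[7] B. Dembin, D. Elboim and R. Peled, arXiv:2504.10379.

[8] F. Otto, M. Palmieri and C. Wagner, arXiv:2503.12471; F. Otto and M. Palmieri, arXiv:2604.27519.

[9] T. Ried and C. Wagner, arXiv:2412.17625.

[10] X. Cheng, F. Otto and M. Palmieri, arXiv:2609.08726.

[11] T. Leighton and P. Shor, Combinatorica **9**, 161 (1989); M. Talagrand, *Upper and Lower Bounds for Stochastic Processes* (Springer, 2014).

[12] G. Pisier, in *Probability and Analysis*, Lecture Notes in Math. **1206** (Springer, 1986), p. 167, Theorem 2.2.

[13] A. W. van der Vaart and J. A. Wellner, *Weak Convergence and Empirical Processes* (Springer, 1996), Theorem 2.6.7.

[14] W. T. Tutte, J. Combin. Theory **8**, 45 (1970).

[15] I. Bárány and V. S. Grinberg, Linear Algebra Appl. **41**, 1 (1981).

[16] B. Aronov, A. Donakonda, E. Ezra and R. Pinchasi, *On pseudo-disk hypergraphs*, Comput. Geom. **92** (2021).

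[17] P. W. Shor, Combinatorica **6**, 179 (1986).

[18] P. W. Jones, Invent. Math. **102**, 1 (1990).
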